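\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumitem,hyperref}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Sp}{Sp}\DeclareMathOperator{\SU}{SU}\DeclareMathOperator{\GU}{GU}
\DeclareMathOperator{\PSU}{PSU}\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\Swan}{\mathsf{Swan}}
\newcommand{\F}{\mathbb{F}}\newcommand{\A}{\mathbb{A}}
\newcommand{\cF}{\mathcal{F}}\newcommand{\cL}{\mathcal{L}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{crl}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{dfn}{Definition}
\numberwithin{equation}{section}
\setlist[enumerate]{label={\upshape(\alph*)}}

\begin{document}
\title{Airy sheaves and exceptional planar polynomials\\ in characteristic three}
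\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a polynomial in characteristic $3$ which is planar on infinitely many finite fields is equivalent to $x^{3^k+1}$, to a Coulter--Matthews monomial, or to a Ding--Yuan trinomial. The proof works in every odd characteristic, so it finishes the classification of exceptional planar polynomials. It also shows that the Coulter--Matthews monomials account for all non-quadratic polynomials in odd characteristic whose trace is bent on infinitely many finite fields.
\end{abstract}

\tableofcontents

\section{Introduction}
Let $p$ be an odd prime and $K$ a finite field of characteristic $p$. A polynomial $f\in K[x]$ is \emph{planar} on a finite extension $\F_Q$ of $K$ if $x\mapsto f(x+a)-f(x)$ permutes $\F_Q$ for every $a\in\F_Q^\times$. Dembowski and Ostrom \cite{DO} introduced such functions in order to construct projective planes. One calls $f$ \emph{exceptional planar} if it is planar on infinitely many extensions of $K$. The known examples come from
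$$x^{p^k+1},\qquad x^{(3^k+1)/2},\qquad x^{10}-ux^6-u^2x^2 .$$
The last two families exist only for $p=3$. The second, due to Coulter and Matthews \cite{CM}, gives planes which are not translation planes. The third was used by Ding and Yuan \cite{DY} to construct new skew Hadamard difference sets.

It is natural to ask whether this list is complete. For monomials the question was studied by Hernando, McGuire and Monserrat \cite{HMM} and answered by Leducq \cite{Led} and Zieve \cite{Zi}. For arbitrary polynomials, Caullery, Schmidt and Zhou \cite{CSZ} obtained a partial classification, which restricts the degree and the highest terms of $f$. The analogous problem in characteristic $2$, where planarity is defined differently, was solved by Bartoli and Schmidt \cite{BS}.

The purpose of this paper is to prove that the list is complete. Our main concern is $p=3$, where the non-quadratic and the non-monomial examples live, but we allow any odd $p$ because this costs little. In Theorem \ref{group} we find which primitive Airy sheaves can have traces of constant absolute value on a coset of their monodromy group. In Proposition \ref{rigid} we recover such a sheaf from its local monodromy at $\infty$. This classifies the non-quadratic exceptional bent polynomials (Theorem \ref{bent}). For quadratic polynomials we study a symplectic group over $\F_p$ instead. Proposition \ref{moves} gives lower bounds for its wild inertia groups, and Theorem \ref{tame} deduces that planarity forces its local monodromy at $0$ to be a Singer cycle. The main result, Theorem \ref{mainthm}, follows from these. The proof depends on the classification of finite simple groups.

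The setting is close to that of Lee's work \cite{Lee} on hypergeometric sheaves whose monodromy group normalizes an extraspecial group. There the group is pinned down by playing its local monodromies against its action on the associated symplectic space, and an averaged inequality is turned into an equality by discreteness. Our use of local monodromy parallels the first idea, and a step in Theorem \ref{tame} resembles the second. The slope argument of Lemma \ref{small} is in the spirit of \v{S}uch \cite{Su} and of \cite{AKNOT}. Finite monodromy of Airy sheaves of monomials was classified by Katz and Tiep \cite{KT}, and its relevance to exceptional APN functions is pointed out in \cite{GR}. The last step of the proof uses a degree gap argument as in \cite{AMR,CSZ,AJD}.

\section{Preliminaries}
We write $\F=\overline{\F_p}$ and $\Delta_af=f(x+a)-f(x)$. The \emph{algebraic degree} of a polynomial is the largest sum of base $p$ digits of an exponent occurring in it. We call the polynomial \emph{affine} if this is at most $1$, and \emph{quadratic} if it is $2$. Over an algebraically closed field, $g\sim g'$ means that $g-g'=h^p-h$ for some polynomial $h$. For $f=\sum c_ix^i$ we have
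\begin{equation}\label{AS}
sf\sim\sum_{p\nmid d}\ell_d(s)x^d,\qquad \ell_d(s)=\sum_j(c_{p^jd}\,s)^{p^{-j}} .
\end{equation}
Fix a nontrivial character $\psi$ of $\F_p$, extended to finite fields by the trace.

\begin{dfn}
A polynomial $g$ is \emph{bent} on $\F_Q$ if $|\sum_{x\in\F_Q}\psi(g(x)+tx)|^2=Q$ for all $t\in\F_Q$. It is \emph{exceptional bent} if this holds for infinitely many $\F_Q$ containing its coefficients.
\end{dfn}

It is well known that $f$ is planar on $\F_Q$ if and only if $sf$ is bent on $\F_Q$ for all $s\in\F_Q^\times$.

\begin{dfn}
A polynomial $f\in\F[x]$ is \emph{reduced} if there is no $a\in\F^\times$ with $\Delta_af$ constant, and no $s\in\F^\times$ with $\ell_d(s)=0$ for all $d>1$.
\end{dfn}

\begin{lem}\label{reduce}
Every non-affine $f\in K[x]$ can be written over $K$ as $L_1\circ f_0\circ L_2+A$ with $L_1,L_2$ additive, $A$ affine and $f_0$ reduced. A polynomial of this shape is planar on $\F_Q$ if and only if $f_0$ is planar on $\F_Q$ and $L_1,L_2$ permute $\F_Q$.
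\end{lem}
\begin{proof}
The $a$ with $\Delta_af$ constant form a finite Galois stable group, the kernel of a separable additive $L_2\in K[x]$. On this group $a\mapsto\Delta_af$ is additive and Galois equivariant, so it is given by an additive polynomial over $K$. Subtracting this polynomial from $f$ leaves $f_1\circ L_2$ for some $f_1\in K[x]$. Up to affine terms, $f_1=\sum M_d(x^d)$ with $M_d$ additive, where $d>1$ and $p\nmid d$. Take for $L_1$ a greatest common left divisor of the $M_d$ under composition. The last statement holds because $\Delta_af-L_1\circ(\Delta_{L_2(a)}f_0)\circ L_2$ is constant.
\end{proof}

Let $\cL$ be a lisse sheaf of rank one on $\A^1/\F$ with Swan conductor $D\geq2$ at $\infty$. Its Fourier transform $\cF$ is called an \emph{Airy sheaf} \cite{Su}. It is lisse of rank $r=D-1$ on the $t$-line, and all its slopes at $\infty$ are $1+1/r$. Let $G\leq\GL(V)$ be its geometric monodromy group, and let $I\geq P$ be the images of the inertia and wild inertia groups at $\infty$. Because of the slopes, $V$ is irreducible under $I$, and it remains so modulo any prime other than $p$. If $\cF'$ is the Airy sheaf of $\cL'$, the Plancherel formula gives
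\begin{equation}\label{planch}
\chi_c(\A^1,\cF\otimes\cF'^\vee)=\chi_c(\A^1,\cL\otimes\cL'^\vee)=1-\Swan(\cL\otimes\cL'^\vee).
\end{equation}
In particular the trace zero part $\End^0(V)$ of $\End(V)$ has $\chi_c=0$. Recall also that if $G$ is finite, then it is generated by the conjugates of $P$.

\begin{lem}\label{small}
Suppose that $G$ is finite. Every irreducible representation of $G$ of degree less than $r$, over an algebraically closed field of characteristic other than $p$, is a character $\cL_{\psi(at)}$.
\end{lem}
\begin{proof}
The slopes of such a representation are at most $1+1/r$ and have denominators less than $r$, so they are at most $1$. After twisting by a suitable $\cL_{\psi(-at)}$, one of them is less than $1$ \cite[8.5.7]{GKM}. The twist then has $\chi_c>0$, so it has nonzero coinvariants and is trivial.
\end{proof}

\begin{dfn}
Let $N\leq\GL(V)$ and let $\sigma\in\GL(V)$ normalize $N$. The coset $\sigma N$ is \emph{flat} if each of its elements has trace $0$ on $\End^0(V)$.
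\end{dfn}

\begin{lem}\label{flat}
\begin{enumerate}
\item If $g$ is exceptional bent, then the group $G$ of the Airy sheaf of $\cL_{\psi(g)}$ is finite and has a flat coset.
\item If $f$ is exceptional planar, then $sf$ is exceptional bent for infinitely many $s\in\F$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) Bentness on $\F_Q$ says that the Frobenius elements at all $t\in\F_Q$ have trace $0$ on $\End^0(V)$. The group $G$ is semisimple and irreducible, so modulo scalars it has finite index in its normalizer. Hence infinitely many of the fields in question give the same Frobenius coset $\sigma G$ modulo scalars. This coset is flat by Deligne's equidistribution theorem \cite[3.5]{De}. The function $h\mapsto\Tr(\sigma h\,|\,V)$ then has no zero on the connected semisimple group $G^\circ$, so it is a nonzero constant. Thus $G^\circ$ fixes a nonzero vector, and $G^\circ=1$.

(b) Let $D$ be the largest $d$ with $\ell_d\neq0$. The sums $\sum_x\psi(sf(x)+tx)$ come from a pure, geometrically irreducible lisse sheaf on $\{(s,t):\ell_D(s)\neq0\}$ \cite[Section 2]{GR}. As in (a), its Frobenius coset over some $\F_Q$ is flat. For a suitable $e\geq1$, every $\F_{Q^j}$ with $j\equiv1\pmod e$ gives the same coset. So any $s$ with $\ell_D(s)\ne0$ in one of these fields will do.
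\end{proof}

\section{Airy sheaves with a flat coset}
Until Theorem \ref{bent} we assume the following.
\begin{itemize}
\item[$\mathbf{(P)}$] $D\geq3$, $\Swan(\cL^{\otimes p})\leq1$, no nonzero translation preserves $\cL$, and $G$ is finite.
\end{itemize}
Then $\cL$ has order $p$ or $p^2$, and either $D=p$ or $p\nmid D$. Descend $\cF$ to a finite field and twist it by a quadratic Gauss sum. The determinant then has finite order \cite[Section 2]{AKNOT}, so the arithmetic monodromy group is finite. By Chebotarev's theorem, the character of $G$ on $V$ has values in $\mathbb{Q}(\zeta_{p^2})$. We write $Z=\mathbf{Z}(G)$, and $N$ for the last term of the derived series of $G$.

\begin{prop}\label{quasisimple}
The group $N$ is quasisimple and irreducible on $V$.
\end{prop}
\begin{proof}
By Lemma \ref{small}, a nonzero submodule of $\End^0(V)$ of dimension less than $r$ would give $\cF\otimes\cL_{\psi(at)}\cong\cF$ for some $a\neq0$. This contradicts $\mathbf{(P)}$. A system of imprimitivity gives such a submodule (inside the block scalars), and so does a tensor decomposition (inside the endomorphisms of the smaller factor). By Clifford theory, every noncentral normal subgroup of $G$ is therefore irreducible. Let $E/Z$ be a minimal normal subgroup of $G/Z$.

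Suppose that $E/Z$ is an elementary abelian $l$-group. Then $r=l^m$ and $|E/Z|=r^2$, and $\End^0(V)$ is a direct sum of lines indexed by the nonidentity elements of $E/Z$. Each $G$-orbit of lines gives a connected \'etale cover $Y\to\A^1$ and a rank one sheaf of order $l$ on $Y$. These sheaves have $\chi_c\leq0$ and the total is $0$, so each has $\chi_c=0$. By the Euler--Poincar\'e formula, $Y\cong\A^1$ if $l=p$, and $Y\cong\mathbb{G}_m$ if $l\neq p$.

If $l=p$, it follows that $I$ is transitive on each orbit. The orbit of a nonidentity element fixed by $P$ is then fixed pointwise by $P$, hence by $G$. This gives a submodule of dimension $1$, which is impossible.

If $l\neq p$, then $G$ does not act on $E/Z$ through characters $\cL_{\psi(at)}$, since that would give $Y\cong\A^1$. So $2m\geq l^m$ by Lemma \ref{small}, and $r$ is $2$ or $4$. As $Z$ has no element of order $4$, the group $G$ preserves a quadratic form on $E/Z$. Its image in $\mathbf{O}^\pm_{2m}(2)$ is irreducible, nonabelian and generated by $p$-elements. So $r=4$ and the image is $\mathsf{A}_5$. But $\mathsf{A}_5$ has a character of degree $3$, contrary to Lemma \ref{small}.

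Thus $E/Z$ is a product of $h$ simple groups, which $G$ permutes transitively, and $V=V_1\otimes\cdots\otimes V_h$ with $\dim V_i=a\geq2$. The submodule $\bigoplus\End^0(V_i)$ shows that $h(a^2-1)\geq a^h$. So $h\leq2$ or $(h,a)=(3,2)$. Since $G$ is generated by $p$-elements, $h\neq2$, and $h=3$ would give $p=3$ and $D=9$. Hence $h=1$, and $N=[E,E]$ by Schreier's conjecture.
\end{proof}

\begin{thm}\label{group}
Suppose that $N$ has a flat coset $\sigma N$. Then $p=3$, $N=\PSL_2(q)$ with $q=3^k$ for some odd $k\geq3$, and $r=(q-1)/2$.
\end{thm}
\begin{proof}
Let $S=N/\mathbf{Z}(N)$, and let $\chi$ be the character of $N$ on $V$.

(1) We first collect some restrictions. Flatness shows that $\sigma$ induces an outer automorphism of $N$, and this automorphism fixes $\chi$. By the orthogonality relations on $\sigma N$,
\begin{equation}\label{mult1}
\sigma\text{ fixes no irreducible constituent of }\chi\overline\chi-1\text{ of multiplicity one.}
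\end{equation}
If $\Out(S)$ is a $2$-group, then some element of $\sigma N$ acts on $\End^0(V)$ with $2$-power order. Its trace is $0$, so $r$ is odd in this case.

Next, $\chi$ is not real. Otherwise we can scale $\sigma$ so that it preserves the invariant bilinear form, and then all elements of $\sigma N$ have trace $\pm1$ on $V$. Reduce modulo a prime above $2$ and take the semisimplification for $\langle N,\sigma\rangle$. There is no trivial $N$-constituent, since the reduction is irreducible for $G$ and $N$ is perfect. So some element $e$ of the augmentation ideal of $\overline{\F_2}N$ acts as the identity. This gives $1=\Tr(\sigma)=\Tr(\sigma e)=0$, which is absurd.

Finally, by Lemma \ref{small}, every representation of $G$ in characteristic other than $p$ which is nontrivial on $N$ has degree at least $r$. We refer to this as \emph{minimality}. The irreducible characters of $G/NZ\leq\Out(S)$ have degree less than $r$, so $G/NZ$ is an elementary abelian $p$-group.

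(2) Suppose that $S$ is sporadic, the Tits group, or $\mathsf{A}_n$ with $n\neq6$. Then $|\Out(S)|=2$, $r$ is odd and $G=NZ$. The outer automorphism inverts the center of a triple cover, so $N=S$. By minimality, $\chi$ has least degree among the nontrivial characters of $S$. By \cite{Atlas}, the only non-real possibilities are the characters of degree $51$ of $He$ and of degree $85$ of $J_3$. The outer automorphism moves these.

(3) Suppose that $S$ is of Lie type over $\F_q$ with $p\nmid q$, and let $\mathfrak g$ be the Lie algebra of the ambient adjoint group. A subgroup of $G$ of index $1$ or $p$ acts on $\mathfrak g$, and the index can be $p$ only if $q$ is a $p$th power. Minimality gives $r\leq\dim\mathfrak g$ or $r\leq p\dim\mathfrak g$ accordingly. The bounds of \cite{LS} leave finitely many groups, all with $r\leq52$.

We treat at the same time the exceptional covers in characteristic $p$. For these, $p=3$ and $S$ is $\mathsf{A}_6$, $\PSU_4(3)$, $\Omega_7(3)$ or $G_2(3)$. Here $r$ is odd, and it is at most $5$, $21$, $78$ or $14$ respectively.

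By \cite{Atlas,HM}, the non-real characters in these ranges which are fixed by an outer automorphism are the following.
\begin{center}
\begin{tabular}{l|l|l}
$N$&$r$&why it is impossible\\\hline
$4_1.\PSL_3(4)$, ${}^2B_2(8)$&$8$, $14$&$\sqrt{-1}\in\mathbb{Q}(\chi)$\\
$6.\PSL_3(4)$, $6_1.\PSU_4(3)$&$6$&$\chi\overline\chi-1$ is irreducible\\
$3_1.\PSU_4(3)$&$15$ or $21$&$G$ has a $2$-modular representation of degree $6$\\
$\SU_6(2)$&$21$&$G$ has a $2$-modular representation of degree $20$
\end{tabular}
\end{center}

(4) So $S$ is of Lie type over $\F_q$ with $p\mid q$, and $N$ is not an exceptional cover. If $S$ is of type $D_4$ or unitary of even dimension, let $\theta$ be its smallest nontrivial unipotent character. This extends to $\Aut(S)$ by \cite{Mal}. In the other cases let $\theta$ be a nontrivial character of $S$ of least degree. There are at most two of these and $G/NZ$ is cyclic of odd order, so $\theta$ extends to $G/Z$. By minimality $r\leq\theta(1)$ in every case.

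The characters of $N$ up to this degree are listed in \cite{TZ,Lu,Atlas}. The non-real ones are Weil characters of unitary groups, and Weil characters of $\Sp_{2n}(q)$ with $n\geq1$ and $q\equiv3\pmod4$. The former have values in $\mathbb{Q}(\zeta_{q+1})$, which meets $\mathbb{Q}(\zeta_{p^2})$ in $\mathbb{Q}$, so they do not occur.

Let $\omega_+\oplus\omega_-$ be a Weil representation of $\Sp_{2n}(q)$, where $\dim\omega_\pm=(q^n\pm1)/2$. The Weyl operators identify $\End(\omega_+)\oplus\End(\omega_-)$ with the even functions on $\F_q^{2n}$. The two summands are the $(\pm1)$-eigenspaces of the symplectic Fourier transform. Consider the functions with sum zero which vanish at $0$ and are constant on punctured lines. On these, the transform is $q^{1-n}$ times the orthogonality matrix of the lines.

If $n\geq2$, both eigenvalues occur there. The eigenspaces afford the two nontrivial constituents of the rank $3$ permutation character on lines. These are invariant under $\Aut(S)$ and occur only once among the even functions, contrary to \eqref{mult1}. If $n=1$, the Steinberg character rules out $\omega_+$ in the same way. So $n=1$ and $V=\omega_-$.

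If $p>3$, let $\alpha$ be a character of $\F_q^\times$ of order $(p-1)/2$, which is odd. The transform interchanges the functions homogeneous of types $\alpha$ and $\alpha^{-1}$. Hence the principal series character attached to $\alpha$ occurs once in $\End(\omega_-)$. It is invariant under $\Aut(S)$, again contrary to \eqref{mult1}. Therefore $p=3$.
\end{proof}

\begin{prop}\label{rigid}
In the situation of Theorem \ref{group}, $\cL\cong\cL_{\psi(g)}$ with $g=c(x+b)^{(q+1)/2}+b'x$ for some $b,b',c\in\F$.
\end{prop}
\begin{proof}
Since $3\nmid r$, the restriction $V|_P$ is a sum of $r$ distinct linear characters which $I$ permutes cyclically \cite[1.14]{GKM}. So $P$ is abelian, and a complement to $P$ in $I$ maps onto a split torus $C$ of $N\leq G/Z$. The image of $P$ is normalized but not centralized by $C$. It therefore contains a Sylow $3$-subgroup $U$ of $N$. As $U$ is self-centralizing in $\Aut(N)$, the image equals $U$. Thus $G=N\times Z$. The projection to $Z$ is some $\cL_{\psi(bt)}$, so after translating $x$ we may assume that $G=N$ and $I=U\rtimes C$.

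Put $t=\tau^r$. Then $V|_I$ is induced from $\cL_{\psi(h(\tau))}$, where $h$ is a polynomial of degree $D=r+1$ whose exponents are prime to $3$. The $\F_3$-span of the $h(\zeta\tau)$, $\zeta\in\mu_r$, is the character group of $U$, which is an irreducible $\mu_r$-module. Hence every exponent of $h$ is congruent modulo $r$ to some $3^j$ with $0\leq j<k$. Since $3^{k-1}<r$, we get $h=c_1\tau^D+c_2\tau$.

Let $\xi$ generate $\mu_D$, and let $\cF'$ be the pullback of $\cF$ by $t\mapsto\xi^rt=\xi^{-1}t$. It is the Airy sheaf of the pullback $\cL'$ of $\cL$ by $x\mapsto\xi x$. By Mackey's formula,
$$\Swan(\cF\otimes\cF'^\vee)=\sum_{\zeta\in\mu_r}\deg\bigl(h(\tau)-h(\xi\zeta\tau)\bigr)\leq(r-1)D+1=r^2,$$
where the zero polynomial counts as $0$. So $\Swan(\cL\otimes\cL'^\vee)\leq1$ by \eqref{planch}. In particular $\cL^{\otimes3}$ is invariant under $\xi$, and being of the form $\cL_{\psi(ax)}$ it is trivial. Write $\cL=\cL_{\psi(g)}$ with the exponents of $g$ prime to $3$. Then $g(\xi x)-g(x)$ has degree at most $1$, so $g=cx^D+b'x$.
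\end{proof}

We now drop the assumption $\mathbf{(P)}$.

\begin{thm}\label{bent}
Let $g\in\F[x]$ be exceptional bent. Then either $g\sim g_0$ with $g_0$ quadratic, or $p=3$ and
$$g\sim c\,(L(x)+b)^{(3^k+1)/2}+b'x$$
for some odd $k\geq3$, some separable additive $L\in\F[x]$ and some $b,b',c\in\F$.
\end{thm}
\begin{proof}
Choose a separable additive $L$ of largest degree such that $\cL_{\psi(g)}\cong L^*\cL_1$ for some $\cL_1$ of rank one. A rank one sheaf which is invariant under a cyclic group of translations descends to the quotient. So no nonzero translation preserves $\cL_1$. Also $L^*\cL_1^{\otimes p}$ is trivial, so $\Swan(\cL_1^{\otimes p})\leq1$. If $\Swan(\cL_1)\leq2$, then $\cL_1=\cL_{\psi(cx^2+b'x)}$ and we are in the first case.

Otherwise let $\cF_1$, $G_1$ and $N_1$ be attached to $\cL_1$. The Airy sheaf of $\cL_{\psi(g)}$ is the direct image of $\cF_1$ under the isogeny dual to $L$. Its group $G$ is finite by Lemma \ref{flat}, so $\cL_1$ satisfies $\mathbf{(P)}$. Let $N$ be the last term of the derived series of $G$. By Proposition \ref{quasisimple}, $V|_N=\bigoplus V_j\otimes M_j$, where the $V_j$ are distinct irreducible modules on each of which $N$ acts as a copy of $N_1$, and the $M_j$ are multiplicity spaces.

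Let $\sigma G$ be flat, with $\sigma$ scaled to have finite order. On each summand that it stabilizes, write $\sigma=\sigma_j\otimes\sigma_j'$ with both factors of finite order, and put $c_j=\Tr(\sigma'_j)$. Then
$$\Bigl|\sum_jc_j\Tr(\sigma_jh\,|\,V_j)\Bigr|=1\qquad\text{for all }h\in N.$$
Averaging the square over $N$ gives $\sum|c_j|^2=1$. The $|c_j|^2$ are totally nonnegative algebraic integers, so exactly one of them is nonzero. Hence $N_1$ has a flat coset, and Proposition \ref{rigid} applies to $\cL_1$.
\end{proof}

\section{Local monodromy of quadratic polynomials}\label{quad}
In this section $f\in\F[x]$ is quadratic. We discard its affine terms, and write
$$B(x,y)=f(x+y)-f(x)-f(y)=\sum a_{ij}x^{p^i}y^{p^j},\qquad a_{ij}=a_{ji}.$$
Let $d=\deg f=p^J+p^{J-k}$ with $k\geq0$, and let $m\geq k$ be the largest $i-j$ with $a_{ij}\neq0$. Put $q=p^k$, $\rho=p^{m-k}$ and $a=a_{J,J-k}$. Define
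$$\Phi(s,x)=\sum_{i,j}(a_{ij}sx^{p^i})^{p^{-j}}=\sum_{e=-m}^mA_e(s)x^{p^e},\qquad
H(x,y)=\sum_{i,j}\sum_{l=1}^{j}(a_{ij}sx^{p^i}y^{p^j})^{p^{-l}} .$$
Then $A_e=A_{-e}^{p^e}$ and $H^p-H=sB(x,y)-y\Phi(s,x)$. So $\langle x,y\rangle:=H(y,x)-H(x,y)$ satisfies
\begin{equation}\label{pair}
\langle x,y\rangle^p-\langle x,y\rangle=y\Phi(s,x)-x\Phi(s,y).
\end{equation}

We regard $\Phi$ as a polynomial in $s^{p^{-J}}$ and $x^{p^{-m}}$; it is separable in the second variable. Let $s$ be transcendental, let $R\subset\overline{\F(s)}$ be the group of roots of $\Phi(s,\cdot)$, and let $\Gamma$ be the Galois group acting on $R$. We have $|R|=p^{2m}$. By \eqref{pair}, $\langle\,,\rangle$ is a $\Gamma$-invariant alternating form on $R$ with values in $\F_p$. It is nondegenerate, since for $0\neq y\in R$ the polynomial $\langle\cdot,y\rangle$ has only $|R|/p$ roots. This is the pairing studied in \cite{Po}.

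For $s_0\in\F\cup\{\infty\}$, choose an absolute value on $\overline{\F(s)}$ above $s_0$, and let $P(s_0)\leq\Gamma$ be the wild inertia group. For $s_0=0$ put
$$R_1=\{x\in R:|x|\leq1\},\qquad R_2=\{x\in R:|sx^d|\leq1\}.$$
The Newton polygon of $\Phi(s,\cdot)$ shows that $|R_1|=\rho$ and $|R_2|=\rho q^2$, and that $|sx^d|=1$ on $R_2\setminus R_1$. For $x\in R_1$ and $y\in R_2$, every term of $\langle x,y\rangle$ has absolute value less than $1$. Hence $R_2=R_1^\perp$. If $k>0$, reducing $(as)^{1/d}x$ identifies $R_2/R_1$ with the $\F_{q^2}$-line $z^{q^2}=-z$. The inertia group at $0$ acts on this line as $\mu_{q+1}$, so it acts irreducibly.

\begin{prop}\label{moves}
Let $x\in R$, and let $O$ be its orbit under $P(s_0)$.
\begin{enumerate}
\item If $s_0=0$ and $x\in R_2\setminus R_1$, then $x+R_1\subseteq O$.
\item If $s_0=0$ and $x\notin R_2$, then $|O\cap(x+R_2)|$ is a multiple of $p^m$.
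\item Suppose that $s_0=\infty$, or that $s_0\in\F$ and $\Phi(s_0,\cdot)\neq0$. If $|x|>1$, then $O$ contains an element $x+v$ with $\langle v,x\rangle\neq0$. If moreover $|x|$ is maximal, we can take $v$ in the subgroup $R_0$ consisting of $0$ and the nonzero roots of least absolute value.
\end{enumerate}
\end{prop}
\begin{proof}
In all cases $|x|>1$. Let $\epsilon=s-s_0$, or $\epsilon=s$ if $s_0=\infty$. We will choose $y,u,\delta$ with $|u|<|x|$ and $|\delta|<|\epsilon|$ such that
$$y\Phi(s,uU^{p^m})\qquad\text{and}\qquad y\Phi(\delta T^{p^J},x)=\sum(a_{ij}\delta x^{p^i}y^{p^j})^{p^{-j}}T^{p^{J-j}}$$
have Gauss norm $1$. Call their reductions $E(U)$ and $E'(T)$. Since $|u|<|x|$, the polynomial $y\Phi(\delta T^{p^J},uU^{p^m})$ has norm less than $1$. So $y\Phi(s+\delta T^{p^J},x+uU^{p^m})$ reduces to $E(U)+E'(T)$.

The orbit $O$ is the set of roots of a factor of $\Phi$ over a tame extension of the completion at $s_0$. Because $|\delta|<|\epsilon|$, the substitution $s\mapsto s+\delta T^{p^J}$ maps that extension into the Tate algebra in $T$. The Gauss norm is multiplicative, so after scaling our factor reduces to a divisor $F(U,T)$ of $E(U)+E'(T)$. The roots of $F(U,0)$, counted with multiplicity, correspond to the $x+v\in O$ with $|v|\leq|u|$.

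Suppose that $b=\deg E/\deg E'$ is an integer, and give $U$ and $T$ the weights $1$ and $b$. The leading form of $E+E'$ is then a power of an irreducible polynomial $cU^b+c'T$. So $b$ divides $\deg F(U,0)$.

(a) Take $u=1$ and $y=s^{-p^{-J}}$. Then $|y|>|x|$, so $|x^{p^i}y^{p^j}|$ is largest only for $(i,j)=(J-k,J)$. This determines $|\delta|$, which is less than $|s|$. We get $\deg E=\rho$ and $\deg E'=1$, so $b=\rho$.

(b) Take $u=y=s^{-1/d}$. Now $|x|>|y|>1$, so the maximum occurs only for $(i,j)=(J,J-k)$, and again $|\delta|<|s|$. We get $\deg E=\rho q^2$ and $\deg E'=q$, so $b=p^m$.

(c) Take $y=x$ and $\delta=(ax^d)^{-1}$. Then $E'=T+T^q$, or $E'=T$ if $k=0$. Since $\Phi(s,\cdot)$ has Gauss norm at least $1$, we have $|u|<1$. If $s_0=\infty$ then clearly $|\delta|<|\epsilon|$. For finite $s_0$ this follows from $|x\Phi(\epsilon,x)|=|x\Phi(s_0,x)|>1$.

By \eqref{pair}, $E=h^p-h$, where $h(U)$ is the reduction of $\langle uU^{p^m},x\rangle$. The curve $F=0$ contains the origin. It maps finitely, by $z=h(U)$, to the curve $z^p-z+E'(T)=0$. The latter is irreducible because $p$ is odd, so the map is surjective. A point above $(z,T)=(1,0)$ gives $x+v\in O$ with $|v|\leq|u|$ and $\langle v,x\rangle=1$.

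Finally, $A_{-e}u^{p^{-e}}x=(A_ex^{p^e}u)^{p^{-e}}$. So $U^{p^{m-e}}$ occurs in $E$ exactly when $|A_ex^{p^e}|$ is maximal. If $|x|$ is maximal this holds for $e=m$. Then $E$ is separable, and the roots $v$ with $|v|\leq|u|$ form $R_0$.
\end{proof}

\begin{crl}\label{irred}
Every totally isotropic $\Gamma$-submodule of $R$ is contained in $\F$. If $f$ is reduced and $m>0$, then $R$ is irreducible.
\end{crl}
\begin{proof}
We claim that a submodule $W\not\subseteq R_1$ contains $R_2$. If $k=0$, this is Proposition \ref{moves}(b). If $k>0$, part (b) shows that $W$ meets $R_2\setminus R_1$, because $p^m>\rho$. The claim then follows from part (a) and the irreducibility of $R_2/R_1$.

Such a $W$ is not totally isotropic. So the elements of a totally isotropic submodule have no poles above $0$. The same holds above any $s_0\in\F$ with $\Phi(s_0,\cdot)=0$, since there $\Phi(s,\cdot)=\Phi(s-s_0,\cdot)$. By part (c) they have no other poles, so they are constant.

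If $f$ is reduced, then $R\cap\F=0$, so no nonzero submodule lies in $R_1$. Any nonzero submodule $W$ therefore contains $R_2$. Then $W^\perp\subseteq R_1$, so $W^\perp=0$.
\end{proof}

The next consequence concerns polynomials which are not quadratic.

\begin{crl}\label{notransl}
Let $g\in\F[x]$ be reduced, of algebraic degree at least $3$. Only finitely many $s\in\F$ admit an $a\in\F^\times$ with $s\Delta_ag\sim0$.
\end{crl}
\begin{proof}
The condition on $(s,a)$ is algebraic. So it suffices to show, for transcendental $s$, that the Galois stable group $W=\{a\in\overline{\F(s)}:s\Delta_ag\sim0\}$ is trivial. Choose $c_1,\dots,c_j\in\F$, with $j\geq1$, such that $f=\Delta g$ is quadratic for $\Delta=\Delta_{c_1}\cdots\Delta_{c_j}$. Then $W$ is a submodule of the group $R$ attached to $f$.

For $a\in W$ write $s\Delta_ag=h_a^p-h_a$. For $a,a'\in W$ the polynomial $\Delta_{a'}h_a-\Delta_ah_{a'}$ equals its own $p$th power, so it is constant and $\Delta$ kills it. On the other hand, $\Delta h_a-H(a,\cdot)$ is constant. Hence $H(a,a')=H(a',a)$, so $W$ is totally isotropic, and $W\subset\F$ by Corollary \ref{irred}. For $a\in\F$ the relation $s\Delta_ag\sim0$ forces $\Delta_ag$ to be constant, so $a=0$.
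\end{proof}

\section{Determination of the exceptional planar polynomials}
Until Theorem \ref{mainthm}, let $f\in K[x]$ be reduced, quadratic and exceptional planar, and keep the notation of Section \ref{quad}. Fix a large field $\F_Q$ on which $f$ is planar.

For $x$ in a finite extension of $K$, the maps $B(x,\cdot)$ and $\Phi(\cdot,x)$ are adjoint with respect to the trace form. So the curves $B=0$ and $\Phi=0$ have equally many points over every such field, and over $\F_Q$ all their points lie on the two axes. By the Weil bound, the two curves have equally many geometric components, and only the axes are defined over $\F_Q$. The components of $\Phi=0$ other than the axes correspond to the nonzero orbits of $\Gamma$ on $R$.

Let $\sigma\in\Sp(R)$ be a Frobenius element of the decomposition group at $s=0$ over $\F_Q(s)$. It normalizes $\Gamma$ and the inertia group at $0$, it stabilizes $R_1$, and
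\begin{equation}\label{unstable}
\sigma\text{ fixes no nonzero orbit of }\Gamma\text{ on }R.
\end{equation}

\begin{thm}\label{tame}
We have $R_1=0$, that is, $m=k$.
\end{thm}
\begin{proof}
Suppose that $\rho>1$. Among the nonzero $\Gamma$-orbits meeting $R_1$, let $O_1$ be one of least size, and let $O_2=\sigma O_1\neq O_1$. For a function $\phi$ on $R$ and a coset $c\in R/R_2$, put
$$\hat\phi(y)=p^{-m}\sum_{x\in R}\phi(x)\psi(\langle x,y\rangle),\qquad
\nu_c(\phi)=p^{-m}\sum_{x\in c}\phi(x)=\frac1\rho\sum_{v\in R_1}\hat\phi(v)\psi(-\langle c,v\rangle).$$

(1) Let $\phi$ be the indicator function of $O_1$. Write $\nu_c=\nu_c(\phi)$, and let $\overline\nu$ be the mean of the $\nu_c$. The function $\hat\phi$ is constant on orbits, and $\sum|\hat\phi|^2=|O_1|$. By \eqref{unstable}, each nonzero orbit contains at most $(\rho-1)/2$ elements of $R_1$. The choice of $O_1$ now gives
\begin{equation}\label{variance}
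\sum_c(\nu_c-\overline\nu)^2=\frac1\rho\sum_{0\neq v\in R_1}|\hat\phi(v)|^2<\frac12 .
\end{equation}
For $c\neq0$ the number $\nu_c$ is an integer, by Proposition \ref{moves}(b). So these $\nu_c$ have a common value $\nu$. We have $\nu\geq1$ because $R$ is irreducible. Consequently $O_1$ and $O_2$ meet each coset of $R_2$ in equally many points. The transforms of their indicator functions therefore agree on $R_1$.

If $k=0$, it follows that both orbits contain $R\setminus R_1$, which is absurd. So $q\geq3$.

(2) For an orbit $X$ put $X^\circ=X\cap(R_2\setminus R_1)$. Suppose that $O_1^\circ$ is empty. With $\theta=1-1/\rho\geq2/3$, we then have $\nu_0\leq\theta/(2q)\leq\theta/6$. The left side of \eqref{variance} equals
$$\theta(\nu-\nu_0)^2\geq\theta(1-\theta/6)^2\geq\frac23\cdot\frac{64}{81}>\frac12 .$$
This contradiction shows that $O_1^\circ$ is not empty.

(3) Put $e(X,Y)=\sum_{x\in X,\,y\in Y}\psi(\langle x,y\rangle)$. Let $X$ and $Y$ be orbits with $Y^\circ\neq\emptyset$, and let $\kappa(Y)=|Y|/|Y^\circ|$. By Proposition \ref{moves}(a), $Y^\circ$ is a union of cosets of $R_1$. Hence
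$$e(X,Y)=\kappa(Y)e(X,Y^\circ)=\kappa(Y)e(X^\circ,Y^\circ)+|X\cap R_1|\,|Y|.$$
The same holds with the roles of the two arguments interchanged.

As $O_1\neq O_2$, there is an orbit $Y$ with $e(O_1,Y)\neq e(O_2,Y)$. By (1), $Y$ does not meet $R_1$. So $e(O_i,Y)=\kappa(O_1)e(O_i^\circ,Y^\circ)$ for $i=1,2$, and in particular $Y^\circ\neq\emptyset$. Comparing the two expressions for $e(O_i,Y)$ gives
$$\bigl(\kappa(O_1)-\kappa(Y)\bigr)\,e(O_i^\circ,Y^\circ)=|O_1\cap R_1|\,|Y|\neq0\qquad(i=1,2).$$
Hence $e(O_1^\circ,Y^\circ)=e(O_2^\circ,Y^\circ)$, contrary to the choice of $Y$.
\end{proof}

If $k=0$, it follows that $f=L(x^2)$ with $L$ additive. Assume from now on that $k\geq1$. The inertia group at $0$ is then a Singer subgroup $\mu=\mu_{q+1}$ of $\Sp(R)=\Sp_{2k}(p)$. Its normalizer in $\Sp(R)$ is $\mu.C_{2k}$.

We need the following case of Bereczky's theorem \cite{Ber}. Let $w$ be an odd prime power. Let $Y$ be a subgroup of $\Sp_{2n}(w)$, or of $\GU_n(w)$ with $n\geq3$ odd, which contains an irreducible cyclic subgroup of order $w^n+1$. Then $Y$ contains $\Sp_{2n}(w)$ or $\SU_n(w)$ respectively, or $Y$ normalizes a proper extension of the field of scalars, or $Y$ lies in one of
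\begin{gather*}
\SL_2(3)<\Sp_2(5),\qquad 2.\mathsf{S}_4<\Sp_2(7),\qquad\SL_2(5)<\Sp_2(9),\\
2^{1+4}.\mathsf{A}_5<\Sp_4(3),\qquad C_4\times\PSL_2(7)<\GU_3(3).
\end{gather*}

\begin{prop}\label{three}
One of the following holds:
\begin{enumerate}
\item $\Gamma$ normalizes $\mu$, and $|\Gamma|\leq k(q+1)$;
\item $q=27$ and $\Gamma=C_4\times\PSL_2(7)<\GU_3(3)$;
\item $q=9$ and $\Gamma=\SL_2(5)<\Sp_2(9)$.
\end{enumerate}
\end{prop}
\begin{proof}
By \eqref{unstable}, $\sigma\notin\Gamma$. This gives the bound in (a). Suppose that $\Gamma$ does not normalize $\mu$.

If $k=1$, put $M=\F_p$. If $k\geq2$, let $l>2k$ be a primitive prime divisor of $p^{2k}-1$, and let $M\subseteq\F_p[\mu]=\F_{q^2}$ be the centralizer in $\End(R)$ of all elements of order $l$ in $\Gamma$. In both cases $M$ is a proper subfield of $\F_{q^2}$ normalized by $\Gamma$ and $\sigma$. The group $Y=\mathbf{C}_\Gamma(M)$ normalizes no larger field. It lies in a symplectic or unitary group over $M$, so Bereczky's theorem applies.

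The groups $\Sp_{2n}(w)$ and $\SU_n(w)$ are transitive on the nonzero $x$ with $\langle Mx,x\rangle=0$. This set is nonempty and stable under $\sigma$, so \eqref{unstable} excludes them. It also excludes $\SL_2(3)$, $2.\mathsf{S}_4$ and the overgroups of $2^{1+4}.5$, which are transitive on $R\setminus\{0\}$. The remaining subgroups of the listed groups which contain $\mu$ without normalizing it are $\SL_2(5)$ and $C_4\times\PSL_2(7)$, with $M=\F_9$. Each has index at most $2$ in its normalizer in $\Sp(R)$. Since $\sigma\notin\Gamma$, we get $\Gamma=Y$.
\end{proof}

\begin{prop}\label{shape}
There are $c\in K^\times$ and $f_1\in K[x]$ such that $f=c\,(x^{q+1}+f_1)^{p^{J-k}}$, where every exponent of $f_1$ has the form $p^i+p^j$ with $0\leq i\leq j<k$.
\end{prop}
\begin{proof}
We show that the elements of $R$ have no poles above any $s_0\neq0$. Suppose otherwise, and let $P=P(s_0)$, which acts trivially on $R_0$. The roots $x$ of maximal absolute value span $R$. For each of them, Proposition \ref{moves}(c) gives $g\in P$ with $0\neq(g-1)x\in R_0$. In each case of Proposition \ref{three} the group $P$ is cyclic. So a fixed element $z\in P$ of order $p$ is a power of every such $g$. Hence $(z-1)R\subseteq R_0$, and $(z-1)^2=0$.

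In cases (a) and (b), an element of order $p$ acts nontrivially on a conjugate of the field $\F_{q^2}$. All its Jordan blocks then have size $p\geq3$, a contradiction.

In case (c) we have $|P|=3$ and $|(z-1)R|=9$. Consider the polynomial $E$ in the proof of Proposition \ref{moves}(c). It is separable of degree $|R_0|\geq9$. Since $|x|>1>|u|$, no $U^{3^{2-e}}$ with $e<0$ occurs in it, so $\deg E=9$.

Suppose that $U^3$ occurs in $E$. Then $|A_2x^9|=|A_1x^3|=|A_0x|$. Write $|A_e|=|\epsilon|^{\alpha_e}$. The $\alpha_e$ are distinct elements of $\{0\}\cup3^{\mathbb Z}$, and $4\alpha_1=\alpha_2+3\alpha_0$. This forces $\alpha_2=3\alpha_1>0$. As $|A_2|<|A_1|$, the point $s_0$ is finite. But then $\alpha_2=3^{2-J}$, while $\alpha_1\geq3^{2-J}$ because $a_{J,J-1}=0$. This is a contradiction.

So $U^3$ does not occur in $E=h^3-h$, and after scaling $U$ we have $E=U^9-U$. Now $E+E'=(U+T)^9-(U+T)+2T$ is irreducible. Hence the $P$-orbit of $x$ has at least $9$ elements, which is again a contradiction.

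Since there are no poles above $\infty$, we have $\deg A_e\leq\deg A_k$ for all $e$. Since there are none above $\F^\times$, the polynomial $A_k$ has no nonzero root, so $A_k=(as)^{p^{k-J}}$. Therefore $a_{ij}=0$ unless $i,j\geq J-k$, and the assertion follows.
\end{proof}

We can now prove the main result.

\begin{thm}\label{mainthm}
Let $K=\F_{p^n}$ with $p$ odd. A polynomial $f\in K[x]$ is exceptional planar if and only if
$$f(x)=L_1\bigl(F(L_2(x)+b)\bigr)+A(x),$$
where $L_1,L_2\in K[x]$ are additive and permute $K$, $A\in K[x]$ is affine, $b\in K$, and $F$ is one of the following.
\begin{enumerate}
\item $x^{p^k+1}$, with $k\geq0$ and $n/\gcd(n,k)$ odd.
\item $x^{(3^k+1)/2}$, with $p=3$ and $\gcd(k,2n)=1$.
\item $x^{10}-ux^6-u^2x^2$, with $p=3$, $u\in K$ and $n$ odd.
\end{enumerate}
\end{thm}
\begin{proof}
The monomials in (a) and (b) are planar on $K$ exactly under the stated conditions \cite{CM}. The trinomials in (c) are planar on $K$ for odd $n$ \cite{DY}. These conditions, and the bijectivity of $L_1$ and $L_2$, persist in all extensions of large prime degree. So the listed polynomials are exceptional planar.

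Conversely, let $f$ be exceptional planar. Then $f$ is planar on $K$, and by Lemma \ref{reduce} we may assume that it is reduced. It is enough to find the shape of $f$, and to check that $n$ is odd in case (c).

(1) Suppose that $f$ has algebraic degree at least $3$. Let $D$ be the largest $d$ with $\ell_d\neq0$ in \eqref{AS}. By Lemma \ref{flat}(b), Theorem \ref{bent} and Corollary \ref{notransl}, we have $p=3$ and $D=(3^k+1)/2$ with $k\geq3$. Moreover
$$sf\sim c_s(x+b_s)^D+b'_sx$$
for infinitely many $s$. Since $D=2+3+\cdots+3^{k-1}$, this gives
$$\ell_D(s)=c_s,\qquad\ell_{D-1}(s)=-c_sb_s,\qquad\ell_{D-3}(s)=c_sb_s^3 .$$
Hence $\ell_{D-1}^3=-\ell_D^2\ell_{D-3}$ identically.

After replacing $s$ by a suitable power, the $\ell_d$ are additive polynomials. All roots of a nonzero additive polynomial have the same multiplicity, a power of $3$. Suppose that $\ell_{D-1}\neq0$. Comparing orders at $0$ shows that the three multiplicities are equal. The three polynomials then have the same roots, so they are proportional. Thus, whether or not $\ell_{D-1}$ vanishes, $b_s$ is a constant $b\in K$. By \eqref{AS}, $f(x-b)=L_1(x^D)$ up to affine terms, with $L_1$ additive. This is case (b).

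(2) Suppose that $f$ is quadratic. If $k=0$, we are in case (a) by Theorem \ref{tame}. Otherwise, by Proposition \ref{shape}, we may assume that $f=x^{q+1}+f_1$. If $f_1=0$ we are again in case (a). So suppose that $f_1$ has degree $d_1=p^i+p^j$, with $i\leq j<k$.

The curve $X$ defined by $B(x,y)/(xy)=0$ has degree $q-1$. It has $q-1$ distinct points at infinity, lying on the lines $x=\alpha y$ with $\alpha^{q-1}=-1$. No component of $X$ is defined over $\F_Q$, so each has degree at most $(q-1)/2$.

If $\alpha^{p^i}+\alpha^{p^j}\neq0$, then $B(\alpha y,y)$ has degree $d_1$. So the line $x=\alpha y$ meets $X$ at infinity with multiplicity $q+1-d_1$, and the component through that point has at least this degree. Such an $\alpha$ exists because $j-i<k$. Hence $d_1\geq(q+3)/2$, which forces $p=3$, $k\geq2$ and $d_1=2q/3$.

Now every $\alpha$ qualifies, so every component has degree greater than $q/3$. Thus $X$ has exactly two components, and $\Gamma$ has exactly two nonzero orbits. This excludes Proposition \ref{three}(a), where $|\Gamma|<(q^2-1)/2$. It also excludes Proposition \ref{three}(b), where $\Gamma$ preserves a Hermitian form taking three values on nonzero vectors. Therefore $q=9$.

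(3) Write $f=x^{10}-ux^6+vx^4+wx^2$ with $u\neq0$. Then $X$ is given by
$$x^8+y^8+ux^2y^2+v(x^2+y^2)-w=0 .$$
Each of the two quartic factors is constant on four lines through the origin, by the multiplicities found in (2). So the factors are $F_1+c_1$ and $F_2+c_2$, where $F_1$ and $F_2$ are quartic forms, monic in $x$. Comparing homogeneous parts gives
$$v=0,\qquad c_2=-c_1,\qquad w=c_1^2,\qquad c_1(F_2-F_1)=ux^2y^2 .$$
Put $\lambda=u/c_1$. Then $F_1=F_0+\lambda x^2y^2$ and $F_2=F_0-\lambda x^2y^2$ for a form $F_0$ with $F_0^2=x^8+\lambda^2x^4y^4+y^8$. Hence either $\lambda^2=1$ and $F_0=x^4-y^4$, or $\lambda^2=-1$ and $F_0=x^4+y^4$.

In both cases the factors are defined over $K(\lambda)$. They are not defined over $\F_Q$, so $\lambda^2=-1$ and $n$ is odd. Therefore $w=-u^2$, and we are in case (c).
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AJD} C. Agrinsoni, H. Janwa and M. Delgado, A new criterion for the absolute irreducibility of multivariate polynomials over finite fields, arXiv:2602.01583.
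\bibitem{AKNOT} L. Alp\"oge, N. M. Katz, G. Navarro, E. A. O'Brien and P. H. Tiep, Local systems and Suzuki groups, \emph{Contemp. Math.} 800 (2024).
\bibitem{AMR} Y. Aubry, G. McGuire and F. Rodier, A few more functions that are not APN infinitely often, \emph{Contemp. Math.} 518 (2010).
\bibitem{BS} D. Bartoli and K.-U. Schmidt, Low-degree planar polynomials over finite fields of characteristic two, \emph{J. Algebra} 535 (2019).
\bibitem{Ber} \'A. Bereczky, Maximal overgroups of Singer elements in classical groups, \emph{J. Algebra} 234 (2000).
\bibitem{CSZ} F. Caullery, K.-U. Schmidt and Y. Zhou, Exceptional planar polynomials, \emph{Des. Codes Cryptogr.} 78 (2016).
\bibitem{Atlas} J. H. Conway, R. T. Curtis, S. P. Norton, R. A. Parker and R. A. Wilson, \emph{Atlas of Finite Groups}, Clarendon Press, 1985.
\bibitem{CM} R. S. Coulter and R. W. Matthews, Planar functions and planes of Lenz--Barlotti class II, \emph{Des. Codes Cryptogr.} 10 (1997).
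\bibitem{De} P. Deligne, La conjecture de Weil II, \emph{Publ. Math. IH\'ES} 52 (1980).
\bibitem{DO} P. Dembowski and T. G. Ostrom, Planes of order $n$ with collineation groups of order $n^2$, \emph{Math. Z.} 103 (1968).
\bibitem{DY} C. Ding and J. Yuan, A family of skew Hadamard difference sets, \emph{J. Combin. Theory Ser. A} 113 (2006).
\bibitem{GR} F. Garc\'ia-Cort\'es and A. Rojas-Le\'on, Finite monodromy of some two-parameter families of exponential sums, arXiv:2406.10385.
\bibitem{HMM} F. Hernando, G. McGuire and F. Monserrat, On the classification of exceptional planar functions over $\F_p$, \emph{Geom. Dedicata} 173 (2014).
\bibitem{HM} G. Hiss and G. Malle, Low-dimensional representations of quasi-simple groups, \emph{LMS J. Comput. Math.} 4 (2001); corrigenda, 5 (2002).
\bibitem{GKM} N. M. Katz, \emph{Gauss Sums, Kloosterman Sums, and Monodromy Groups}, Princeton University Press, 1988.
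\bibitem{KT} N. M. Katz and P. H. Tiep, \emph{Exponential Sums, Hypergeometric Sheaves, and Monodromy Groups}, Princeton University Press, 2025.
\bibitem{LS} V. Landazuri and G. M. Seitz, On the minimal degrees of projective representations of the finite Chevalley groups, \emph{J. Algebra} 32 (1974).
\bibitem{Led} E. Leducq, Functions which are PN on infinitely many extensions of $\F_p$, $p$ odd, \emph{Des. Codes Cryptogr.} 75 (2015).
\bibitem{Lee} Lee Tae Young, Hypergeometric sheaves and extraspecial groups in even characteristic, arXiv preprint, July 2024.
\bibitem{Lu} F. L\"ubeck, Smallest degrees of representations of exceptional groups of Lie type, \emph{Comm. Algebra} 29 (2001).
\bibitem{Mal} G. Malle, Extensions of unipotent characters and the inductive McKay condition, \emph{J. Algebra} 320 (2008).
\bibitem{Po} B. Poonen, Fractional power series and pairings on Drinfeld modules, \emph{J. Amer. Math. Soc.} 9 (1996).
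\bibitem{Su} O. \v{S}uch, Monodromy of Airy and Kloosterman sheaves, \emph{Duke Math. J.} 103 (2000).
\bibitem{TZ} P. H. Tiep and A. E. Zalesskii, Minimal characters of the finite classical groups, \emph{Comm. Algebra} 24 (1996).
\bibitem{Zi} M. E. Zieve, Planar functions and perfect nonlinear monomials over finite fields, \emph{Des. Codes Cryptogr.} 75 (2015).
\end{thebibliography}
\end{document}
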